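\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{mathptmx}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\PR}{\mathrm{PSL}_2(\RR)}
\newcommand{\PC}{\mathrm{PSL}_2(\CC)}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Laminar groups, Anosov-like actions, and the Martin--Skora conjecture]{On laminar groups, Anosov-like actions, \\ and the Martin--Skora conjecture}
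\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove two conjectures which aim to recognize 3-manifold groups from their dynamics. First, we construct a torsion-free convergence group on the 2-sphere in which no subgroup of finite index is isomorphic to a Kleinian group. This group, which is infinitely generated, is a counterexample to the 1989 conjecture of Martin and Skora. We then construct a one-ended, torsion-free word-hyperbolic group which is not virtually a 3-manifold group, but has a discrete Anosov-like action on a bifoliated plane that is neither trivial nor skew. This refutes the Anosov-like action conjecture. We conclude by showing that the latter also fails for the fundamental group of a closed graph manifold.

\smallskip
\noindent \textbf{MSC classes:} 20F65, 30F40, 37C85, 37D20, 57M60.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
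The fundamental group of a fibered hyperbolic 3-manifold acts on a circle with two invariant laminations, on a plane with two invariant foliations, and on the 2-sphere as a convergence group. Following Thurston \cite{Thurston97} and Baik \cite{Baik}, Alonso, Baik and Samperton \cite{ABS} abstracted the first action into the notion of a \emph{pseudo-fibered} group. They proved that such a group acts on $S^2$, as a convergence group if it is purely hyperbolic, and they proposed to use this action to promote it to a 3-manifold group. The underlying question is whether dynamics of these kinds can come only from 3-manifolds. For the sphere and for the plane, a positive answer is the content of a standing conjecture. In this paper we show that both conjectures are false.

We begin with the sphere. A convergence group on $S^2$ need not be conjugate to a Kleinian group, because one can equivariantly collapse continua in a Kleinian action. Martin and Skora conjectured that every example arises in this way (see \cite{MartinSkora}, and \cite{HruskaWalsh} for a recent discussion).

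\begin{conj}[Martin--Skora]\label{conj:MS}
Every convergence group $G$ on $S^2$ is covered by a Kleinian group. That is, there are a Kleinian group $K$, an isomorphism $K\to G$, and a cellular map $S^2\to S^2$ intertwining the two actions.
\end{conj}

For uniform convergence groups this is Cannon's conjecture, a proof of which has recently been announced \cite{OpenAI}. In Section \ref{sec:sphere} we show that in general not even the isomorphism exists. Put $g_k=\lceil \log(k+1)\rceil$, and for $m\geq 2$ let
\begin{equation}\label{eq:group}
G_m=\Big\langle\, c,\ a_{k,i},\ b_{k,i}\ \ (k\geq 1,\ 1\leq i\leq g_k)\ \Big|\ c^m=\prod_{i=1}^{g_k}[a_{k,i},b_{k,i}]\ \text{ for all } k \,\Big\rangle .
\end{equation}

\begin{thmx}\label{thm:sphere}
The torsion-free groups $G_2$ and $G_2*G_3*G_4*\cdots$ act faithfully on $S^2$ as convergence groups of orientation-preserving homeomorphisms. The first is not isomorphic to a Kleinian group. No finite-index subgroup of the second is isomorphic to a Kleinian group.
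\end{thmx}

The group $G_m$ is that of a book with infinitely many pages. The convergence property requires only that the genera of the pages tend to infinity, while hyperbolic geometry requires that they do so at a definite rate. The closest earlier example is Cremaschi's locally hyperbolic 3-manifold which is not homotopy equivalent to a hyperbolic one \cite{Cremaschi}. What is new here is that this phenomenon occurs for a convergence group on $S^2$.

We turn to the plane. Barthelm\'e, Frankel and Mann \cite{BFM} introduced \emph{Anosov-like actions} to axiomatize the action of $\pi_1(M)$ on the orbit space of a pseudo-Anosov flow, and asked when such an action comes from a flow. Much of the theory of these flows has since been derived from the axioms \cite{BM,BMPZ}. The following conjecture, attributed to Mann, is recorded by Baik in \cite{NY} as a continuation of his program on laminar groups. We include hypotheses which rule out the obvious exceptions, such as indiscrete subgroups of $\widetilde{\mathrm{PSL}}_2(\RR)$.

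\begin{conj}[Anosov-like action conjecture]\label{conj:AL}
Let a finitely generated torsion-free group $G$ have an Anosov-like action on a bifoliated plane which is neither trivial nor skew. Then $G$ is the fundamental group of a 3-manifold with a pseudo-Anosov flow, and the action is the one on its orbit space.
\end{conj}

Positive results are known for veering pairs \cite{BJK}, and under additional hypotheses of properness, closing or convergence \cite{BWZ,BFM25}. Compare also \cite{CL}. In Section \ref{sec:plane} we prove:

\begin{thmx}\label{thm:hyperbolic}
There is a torsion-free, one-ended, word-hyperbolic group $G$, no finite-index subgroup of which is a 3-manifold group, with a transitive Anosov-like action on a bifoliated plane that is neither trivial nor skew.
\end{thmx}

Nor is it enough to assume that the group is a closed 3-manifold group.

\begin{thmx}\label{thm:manifold}
There is a closed graph manifold $M$ such that $\pi_1(M)$ has a transitive Anosov-like action, on a plane that is neither trivial nor skew, which is not conjugate to the orbit space action of any pseudo-Anosov flow on a closed 3-manifold.
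\end{thmx}

In both theorems the group is discrete in the homeomorphism group of the plane, all point stabilizers are cyclic, and there are no infinite product regions. The starting point is a laminar group obtained by amalgamating indiscrete subgroups of $\PR$, in the manner of Kova\v{c}evi\'c \cite{Kovacevic}. Its invariant lamination provides a discrete orbit in the skew plane, over which we take a branched cover.

Two limitations should be stated. The groups of Theorem \ref{thm:sphere} are infinitely generated, and we do not decide Conjecture \ref{conj:MS} for finitely generated groups. Also, our planes contain perfect fits, so Theorem \ref{thm:hyperbolic} does not produce pseudo-fibered groups.

\section{Preliminaries}\label{sec:Prelim}
A \emph{Kleinian group} is a discrete subgroup of $\PC$. A sequence $(f_n)$ of homeomorphisms of $S^2$ \emph{collapses}, with attracting point $a$ and repelling point $b$, if $f_n\to a$ uniformly on compact subsets of $S^2\setminus\{b\}$. A group of homeomorphisms of $S^2$ is a \emph{convergence group} \cite{GM} if each sequence of distinct elements has a collapsing subsequence. Two criteria follow at once from the definition.

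\begin{lem}\label{lem:collapse}
Let $(f_n)$ and $(f_n')$ be sequences of homeomorphisms of $S^2$.
\begin{itemize}
\item[(1)] If $f_n(S^2\setminus R_n)\subset A_n$, where the diameters of $R_n$ and $A_n$ tend to zero, then a subsequence of $(f_n)$ collapses.
\item[(2)] If both sequences collapse, and a homeomorphism $u$ does not send the attracting point of $(f'_n)$ to the repelling point of $(f_n)$, then $(f_nuf'_n)$ collapses. It has the attracting point of $(f_n)$ and the repelling point of $(f'_n)$. \qed
\end{itemize}
\end{lem}

A \emph{bifoliated plane} is a plane $P$ with two transverse foliations. They may have isolated prong singularities, with at most one on each leaf. A \emph{rectangle} is an open subset isomorphic to $(0,1)^2$ with its product foliations. A \emph{totally ideal quadrilateral} is a rectangle bounded by four leaves, consecutive ones making perfect fits. In particular, none of its corners is a point of $P$. An \emph{infinite product region} is a properly embedded, product-foliated copy of $[0,1]\times[0,\infty)$.

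\begin{defn}[\cite{BFM}; see also \cite{BM}]\label{defn:AL}
An action of $G$ on $P$ preserving each foliation is \textbf{transitive Anosov-like} if the following hold.
\begin{itemize}
\item[(A1)] If a nontrivial element preserves a leaf, then it fixes a point on that leaf, topologically contracts one leaf through this point, and topologically expands the other.
\item[(A2)] Some orbit is dense.
\item[(A3)] The points with nontrivial stabilizer are dense.
\item[(A4)] Every singular point has nontrivial stabilizer.
\item[(A5)] A leaf which is not separated from some other leaf, in the leaf space of its foliation, has nontrivial stabilizer.
\item[(A6)] There are no totally ideal quadrilaterals.
\end{itemize}
\end{defn}

The \emph{trivial} plane is $\RR^2$ with its horizontal and vertical foliations. The \emph{skew} plane is its subset
$$Q=\{(x,y)\in\RR^2 : x<y<x+1\}.$$
We write $S^1=\RR/\ZZ=\partial\HH^2$ and $T(x)=x+1$. Lifts to $\RR$ of orientation-preserving homeomorphisms of $S^1$ act diagonally on $Q$, and $Q/\langle T\rangle$ is the space of oriented geodesics of $\HH^2$.

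The only property of flows that we need is the following consequence of the closing lemma.

\begin{thm}[{\cite[Proposition 1.4.7]{BM}}]\label{thm:closing}
Let $P$ be the orbit space of a pseudo-Anosov flow on a closed 3-manifold $M$. Every nonsingular point of $P$ has a neighborhood $V$ such that each $g\in\pi_1(M)$ with $gV\cap V\neq\emptyset$ has a fixed point in $P$.
\end{thm}

\section{Books of surfaces and convergence group actions on $S^2$}\label{sec:sphere}
Fix $m\geq 2$. Let $F_k<G_m$ be generated by the $a_{k,i}$ and $b_{k,i}$. It is the fundamental group of a surface of genus $g_k$ with one boundary component, represented by $c^m$. The group $G_m$ is the fundamental group of a star of groups, with $\langle c\rangle$ at the center, the $F_k$ at the tips, and edge groups $\langle c^m\rangle$. Since $\langle c^m\rangle$ is malnormal in $F_k$, Bass--Serre theory shows that $G_m$ is torsion-free, that it contains no $\ZZ^2$, and that $\langle c\rangle$ is malnormal. The elements outside $\langle c\rangle$ are those with a normal form
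\begin{equation}\label{eq:normal}
w=c^{j_0}\gamma_1c^{j_1}\cdots\gamma_nc^{j_n},\qquad n\geq 1,\quad \gamma_i\in F_{k_i}\setminus\langle c^m\rangle,
\end{equation}
in which $m\nmid j_i$ whenever $k_i=k_{i+1}$.

\subsection{Construction of the action}
Identify $S^2$ with $\CC\cup\{\infty\}$, and call $|dz|/|z|$ the \emph{flat} metric on $\CC^*$. It dominates the spherical metric. For a small constant $L>0$, chosen below, let $c$ act by the flat isometry
$$c(z)=e^{(L+2\pi i)/m}z,\qquad\text{so that}\qquad c^m(z)=e^Lz.$$
Choose pairwise disjoint nondegenerate closed subintervals of $(0,2\pi/m)$, indexed by $k\geq0$. Let $D_k\subset \CC^*$ be the set of points with argument in the $k$-th interval. We call the sets $c^jD_k$, for $0\leq j<m$ and $k\geq 0$, the \emph{sectors}. They are pairwise disjoint, and convex in the flat metric.

\begin{lem}\label{lem:pages}
If $L$ is small enough, the action of $\langle c^m\rangle$ extends to an orientation-preserving action of $F_k$ on $S^2$, for every $k\geq1$, with the following properties. To each $\gamma\in F_k\setminus\langle c^m\rangle$ are associated subsets $A(\gamma),R(\gamma)$ of $D_k$, and a number $\epsilon(\gamma)\leq 1$ bounding their flat diameters, such that:
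\begin{itemize}
\item[(1)] $\gamma(S^2\setminus R(\gamma))\subset A(\gamma)$;
\item[(2)] $\gamma$ is $\frac12$-Lipschitz in the flat metric on every sector other than $D_k$;
\item[(3)] for each $\eta>0$, the elements with $\epsilon(\gamma)\geq\eta$, for all $k$ together, lie in finitely many double cosets of $\langle c^m\rangle$.
\end{itemize}
\end{lem}

\begin{proof}
We first choose Fuchsian actions with wide collars (compare \cite{Basmajian}). A one-vertex triangulation of the closed surface of genus $g_k$ has $4g_k-2$ triangles. Replace each triangle by a right-angled hexagon whose three unglued sides have length $L/(12g_k-6)$. This gives a hyperbolic surface of genus $g_k$ with one geodesic boundary component, of length $L$. The glued sides have a common length $2r_k$, which tends to infinity as $L/g_k\to0$. The open $r_k$-neighborhoods of the unglued sides of a hexagon are disjoint, and fit together into an embedded collar. So distinct boundary geodesics of the universal cover are at least $2r_k$ apart.

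Realize $F_k$ as the corresponding Fuchsian group, with $c^m(z)=e^Lz$ and with limit set in $[0,\infty]$. Each $\gamma\in F_k\setminus\langle c^m\rangle$ has the form
$$\gamma(z)=a\,\frac{z-p}{z-q},\qquad a,p,q>0 .$$
Put $\delta=|\log(p/q)|$. This is the length of the orthogonal projection of the geodesic $(p,q)=\gamma^{-1}(0,\infty)$ to the geodesic $(0,\infty)$. It depends only on the distance between them, and tends to zero as that distance grows. Thus $\delta$ is uniformly as small as we wish when $L$ is small. Moreover, only finitely many double cosets have $\delta$ above a given positive bound, since $r_k\to\infty$ and a compact surface has finitely many orthogeodesics of bounded length.

If $z$ is outside the flat disk of radius $\sqrt\delta$ about $q$, then
$$\Big|\frac{\gamma(z)}{a}-1\Big|=\frac{|p-q|}{|z-q|}\leq\frac{e^\delta-1}{1-e^{-\sqrt\delta}}\leq 2\sqrt\delta .$$
So $\gamma(z)$ is in the flat disk of radius $3\sqrt\delta$ about $a$. Both disks lie in the right half-plane. In the left half-plane, the norm of the derivative of $\gamma$ in the flat metric is
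$$\Big|\frac{z\gamma'(z)}{\gamma(z)}\Big|=\frac{|z|\,|p-q|}{|z-p|\,|z-q|}\leq\frac{|p-q|}{\max(p,q)}\leq\delta .$$

Now we squeeze. Let $\phi_k$ be the orientation-preserving homeomorphism of $S^2$ which preserves $|z|$, maps the closed right half-plane onto $\overline{D_k}$, and is affine in $\arg z$ on the right and left half-planes. It commutes with $c^m$ and is 2-Lipschitz in the flat metric. Its inverse is 1-Lipschitz on each sector other than $D_k$. Conjugate the Fuchsian action by $\phi_k$, and let $R(\gamma)$ and $A(\gamma)$ be the images of the two disks. The assertions hold with $\epsilon(\gamma)=12\sqrt\delta$.
\end{proof}

These actions define an action of $G_m$ on $S^2$.

\begin{prop}\label{prop:convergence}
The group $G_m$ acts faithfully, as a convergence group.
\end{prop}

\begin{proof}
Let $w$ be as in \eqref{eq:normal}. For $1\leq i\leq n$, write $w=w'\gamma_iw''$. Then
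\begin{equation}\label{eq:pingpong}
w\big(S^2\setminus (w'')^{-1}R(\gamma_i)\big)\subset w'A(\gamma_i).
\end{equation}
The condition on the normal form says that $c^{j_l}D_{k_{l+1}}\neq D_{k_l}$ for $1\leq l<n$. Apply parts (1) and (2) of Lemma \ref{lem:pages} one letter at a time. We find that $w'A(\gamma_i)$ and $(w'')^{-1}R(\gamma_i)$ lie in sectors, and have flat diameters at most $2^{1-i}\epsilon(\gamma_i)$ and $2^{i-n}\epsilon(\gamma_i)$ respectively. In particular $w$ moves both $0$ and $\infty$ into $\CC^*$, so the action is faithful.

Consider a sequence of distinct elements. We may assume that they lie outside $\langle c\rangle$. If their lengths $n$ are unbounded, apply Lemma \ref{lem:collapse}(1) to \eqref{eq:pingpong} with $i=\lceil n/2\rceil$. If $\min_i\epsilon(\gamma_i)$ is not bounded away from zero, do the same with the minimizing index.

Otherwise we use Lemma \ref{lem:pages}(3). After absorbing powers of $c^m$ into the exponents and passing to a subsequence, $n$ and all the $\gamma_i$ are constant, and each $j_i$ is either constant or tends to $\pm\infty$. The elements then have the form $u_0c^{l_1}u_1\cdots c^{l_s}u_s$, where $s\geq1$, the $u_i$ are constant, and $l_i\to\pm\infty$. The elements $u_1,\dots,u_{s-1}$ lie outside $\langle c\rangle$, so they move $\{0,\infty\}$ off itself. The sequence collapses by Lemma \ref{lem:collapse}(2).
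\end{proof}

\begin{prop}\label{prop:freeproduct}
The free product of the groups $G_m$, $m\geq2$, acts faithfully on $S^2$ as a convergence group.
\end{prop}

\begin{proof}
This is a Klein combination. For each $m$, take a round disk $U$ in the unused sector $D_0$ whose translates under $\langle c\rangle$ are disjoint. By the preceding proof, every nontrivial element of $G_m$ moves $U$ off itself, and is 1-Lipschitz on $U$ in the flat metric. Choose a M\"obius coordinate in which $U=\{|z|\geq1\}$. The nontrivial elements now map $U$ into the unit disk, and are uniformly Lipschitz on $U$ as functions of $1/z$.

Choose disjoint closed round disks $\Delta_m$ in the unit disk, with centers $z_m$. Their diameters tend to zero. Conjugate $G_m$ by $z\mapsto z_m+t_mz$. If $t_m$ is small enough, each nontrivial element of $G_m$ maps $S^2\setminus\Delta_m$ into $\Delta_m$, and is $\frac12$-Lipschitz there in the spherical metric. The free product acts faithfully by the ping-pong lemma.

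Let $f_1\cdots f_n$ be a reduced word, with $f_i\in G_{m_i}$. For each $i$, it maps the complement of $(f_{i+1}\cdots f_n)^{-1}\Delta_{m_i}$ into $f_1\cdots f_{i-1}\Delta_{m_i}$. So Lemma \ref{lem:collapse}(1) applies to any sequence of words in which $n$ or $\max_i m_i$ is unbounded. For any other sequence of distinct words, we may assume that $n$ and the $m_i$ are constant. By Proposition \ref{prop:convergence}, we may also assume that each letter $f_i$ is constant or collapses, the latter for at least one $i$. The attracting and repelling points of a collapsing letter lie in $\Delta_{m_i}$, and Lemma \ref{lem:collapse}(2) applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sphere}}
In this subsection $K$ is a normal subgroup of $G_m$ of index $d<m$. We suppose that $K$ has been identified with a Kleinian group, and derive a contradiction. Let $u=c^e$ generate $K\cap\langle c\rangle$, where $1\leq e\leq d$. The first step is the reason for the $m$-th root in \eqref{eq:group}.

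\begin{lem}\label{lem:loxodromic}
Every $G_m$-conjugate of $u$ is loxodromic.
\end{lem}

\begin{proof}
Conjugation by $G_m$ gives automorphisms of $K$, so it is enough to treat $u$. Suppose that $u$ is parabolic. The group $K_0=K\cap\langle c,F_1,F_2\rangle$ is finitely generated and contains no $\ZZ^2$, so $u$ generates a rank one cusp group of $K_0$. By the relative core theorem \cite{McCullough}, $\HH^3/K_0$ has a compact core $N$ in which $u$ is represented by a simple closed curve on $\partial N$. By Thurston's hyperbolization theorem (see \cite{Morgan}), $N$ is also the Kleinian manifold of a convex cocompact representation of $K_0$. We use this representation for the rest of the proof. In it $u$ is loxodromic, and preserves an open arc $\beta$ in the domain of discontinuity joining the two points of $\Fix_u$.

The group $\Pi=K\cap\langle F_1,F_2\rangle$ is a closed surface group containing $u^m$. In the Bass--Serre tree, $\langle F_1,F_2\rangle$ preserves a subtree with exactly two edges at the vertex fixed by $c$, namely those leading to the vertices of $F_1$ and $F_2$. As $m\nmid e$, this subtree meets its $u$-translate only in that vertex. Hence $\Pi\cap u\Pi u^{-1}\subset\langle c\rangle$.

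Finitely generated subgroups of a convex cocompact group of infinite covolume are convex cocompact \cite{Morgan}. The limit sets of two such subgroups meet exactly in the limit set of their intersection \cite{SS}. So the limit set of $\Pi$ is a Jordan curve which meets its $u$-translate exactly in $\Fix_u$. Let $\alpha$ be one of the two open arcs into which $\Fix_u$ divides this curve. Then $u^m\alpha=\alpha$ and $u\alpha\cap\alpha=\emptyset$. But $\alpha$ separates the disk $S^2\setminus\overline\beta$, and $u$ preserves each side of $\beta$. Therefore $u$ maps one component of $S^2\setminus(\overline\beta\cup\alpha)$ to a proper subset of itself. This contradicts $u^m\alpha=\alpha$.
\end{proof}

Let $\mathcal A$ be the set of axes in $\HH^3$ of the $G_m$-conjugates of $u$. By discreteness and the malnormality of $\langle c\rangle$, it is in $K$-equivariant bijection with $G_m/\langle c\rangle$, and distinct axes have no common endpoint. These axes cover finitely many closed geodesics in $\HH^3/K$. Let $\ell_0$ be the smallest of their lengths.

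\begin{lem}\label{lem:short}
For every $k$, there are two distinct cosets $f\langle c\rangle$ and $f'\langle c\rangle$, with $f,f'\in F_k$, whose axes are at distance at most $2\operatorname{arcsinh}(4\pi d\,g_k/\ell_0)$.
\end{lem}

\begin{proof}
The group $K\cap F_k$ is the fundamental group of a compact surface $S$ with $|\chi(S)|\leq 2dg_k$. The boundary components of $\widetilde S$ correspond to the cosets $f\langle c\rangle$ with $f\in F_k$. Triangulate $S$ with all vertices on $\partial S$, and spin the vertices around the boundary to obtain a pleated surface \cite[Chapter 8]{ThurstonNotes}. This gives a hyperbolic metric on $S$ with geodesic boundary, and an equivariant 1-Lipschitz map $\widetilde S\to\HH^3$ sending each boundary geodesic isometrically onto the corresponding axis. An embedded collar of $\partial S$ of width $r$ has area at least $\ell_0\sinh r$, while $S$ has area at most $4\pi d g_k$. For the maximal such $r$, two distinct boundary geodesics of $\widetilde S$ are at distance $2r$.
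\end{proof}

A ball of radius $R$ in $\HH^3$ has volume $O(e^{2R})$, so it contains $O(e^{2R})$ points of a fixed $K$-orbit. Since $\mathcal A$ covers finitely many closed geodesics, there are $O(e^{2R})$ orbits of pairs of axes at distance at most $R$. The two cosets in Lemma \ref{lem:short} are vertices of the Bass--Serre tree whose midpoint is the vertex of $F_k$. Hence different values of $k$ give different orbits of pairs. Counting the pairs given by $F_1,\dots,F_k$, we obtain
$$k=O(g_k^4),$$
which is false for $g_k=\lceil\log(k+1)\rceil$. So no normal subgroup of $G_m$ of index less than $m$ is isomorphic to a Kleinian group.

In particular $G_2$ is not isomorphic to a Kleinian group. Any finite-index subgroup of $G_2*G_3*\cdots$ contains a normal subgroup of the free product of some finite index $d$. Intersecting the latter with $G_m$ for $m>d$ shows that the subgroup is not isomorphic to a Kleinian group. Together with Propositions \ref{prop:convergence} and \ref{prop:freeproduct}, this proves Theorem \ref{thm:sphere}. \qed

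\section{Laminar groups, branched covers, and Anosov-like actions}\label{sec:plane}

\subsection{Two indiscrete groups}
We start from groups which have the parabolic elements of a cusped Fuchsian group, but are not discrete.

\begin{defn}\label{defn:admissible}
A subgroup $\Gamma<\PR$ with elements $h_1,\dots,h_r$ is \textbf{admissible} if
\begin{itemize}
\item $\Gamma$ is torsion-free and word-hyperbolic, and the $\langle h_i\rangle$ form a malnormal family,
\item the parabolic elements of $\Gamma$ are exactly the conjugates of the nonzero powers of the $h_i$,
\item $\Gamma$ contains an elliptic element, necessarily of infinite order, and
\item the action on $\RP$ lifts to an action on $\RR$ in which every $h_i$ has a fixed point.
\end{itemize}
\end{defn}

Let $\Sigma_0$ be a hyperbolic sphere with four geodesic boundary components, and put
$$\Gamma_0=\pi_1(\Sigma_0)=\langle h_1,h_2,h_3,h_4\mid h_1h_2h_3h_4=1\rangle.$$
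Choose $w\in\Gamma_0$, not a proper power, which has three conjugates with pairwise crossing axes in $\widetilde\Sigma_0$. For instance, take the primitive root of $x^Ny^Nz^N$, where $x,y,z$ have pairwise crossing axes and $N$ is large. Let $\Gamma_1=\Gamma_0*_{\langle w\rangle}\Gamma_0$. It is word-hyperbolic by \cite{BF}, and the eight boundary subgroups form a malnormal family in it. The next lemma is a standard genericity argument, of the kind developed in \cite{KKM}.

\begin{lem}\label{lem:admissible}
Both $\Gamma_0$ and $\Gamma_1$, with their boundary elements, embed in $\PR$ as admissible groups.
\end{lem}

\begin{proof}
For $i=1,2,3$, send $h_i$ to the matrix
$$I+t_i\begin{pmatrix}-\xi_i&\xi_i^2\\-1&\xi_i\end{pmatrix},$$
and impose the equation $\tr(h_1h_2h_3)=2$. This equation is affine in $t_3$, and the coefficient of $t_3$ is nonzero at any solution with $\tr(h_1h_2)\neq2$. Solving for $t_3$ gives a family of representations of $\Gamma_0$ whose entries are rational functions, over $\mathbb Q$, of $t_1,t_2,\xi_1,\xi_2,\xi_3$.

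The family contains a Fuchsian uniformization of the four-punctured sphere. Here the sign of the fourth trace is correct because, for a Fuchsian pair of pants with $xyz=I$, the product of the traces of $x,y,z$ is negative. So for algebraically independent parameters the representation is faithful, and only the peripheral elements are parabolic. Choose such parameters near a point of the family where $h_1h_2$ is elliptic and $h_3=h_2^{-1}$. Then $h_1h_2$ is still elliptic. Lift $h_1,h_2,h_3$ to homeomorphisms of $\RR$ with fixed points. The translation number of their product is an integer close to zero, so the product has a fixed point too. Thus $\Gamma_0$ is admissible.

For $\Gamma_1$, use this representation on the first factor, and its conjugate by $s$ on the second, where $s$ is in the one-parameter subgroup through $w$. Diagonalize $w$ over $\CC$, so that $s=\operatorname{diag}(t,t^{-1})$. No $a\in\Gamma_0\setminus\langle w\rangle$ has a zero entry, since otherwise $w$ and $awa^{-1}$ would generate a solvable subgroup of the free group $\Gamma_0$. An element of $\Gamma_1$ which is not conjugate into a factor has the trace of some product
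$$a_1(sa_2s^{-1})\cdots a_{2n-1}(sa_{2n}s^{-1}),\qquad a_i\in\Gamma_0\setminus\langle w\rangle .$$
This is a Laurent polynomial in $t$, in which the coefficient of $t^{2n}$ is a product of entries of the $a_i$. So for all but countably many $s$, none of these traces equals $\pm2$. The representation is then faithful and has no new parabolics. Finally, lifts of $s$ and $w$ to $\RR$ commute, so the lift of $\Gamma_0$ and its conjugate by a lift of $s$ define the required lift of $\Gamma_1$.
\end{proof}

\subsection{A laminar group}
Let $\Gamma$ be admissible. Let $H$ be its double along the $\langle h_i\rangle$, that is, the fundamental group of the graph of groups with two vertex groups $\Gamma$ joined by $r$ edges with groups $\langle h_i\rangle$. Let $\mathcal T$ be its Bass--Serre tree.

Let $\Xi\subset\RP$ be the set of parabolic fixed points of $\Gamma$. It is dense, as $\Gamma$ contains an irrational rotation. Parabolics with a common fixed point commute, so malnormality identifies $\Xi$ with $\bigsqcup_i\Gamma/\langle h_i\rangle$. This gives a circular order on the edges at each vertex of $\mathcal T$. We keep this order at the vertices in one $H$-orbit, and reverse it at the vertices in the other.

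Now let $\mathcal L\subset\HH^2$ be the preimage of a simple closed geodesic on a closed hyperbolic surface. It is locally finite, its endpoints are dense in $S^1$, and distinct leaves have no common endpoint. A \emph{gap} will mean a component of $\HH^2\setminus\mathcal L$. The sides of a gap form a countable dense circular order, and any two pointed orders of this kind are isomorphic. Working outward from a vertex, we can therefore identify $\mathcal T$ with the tree dual to $\mathcal L$, respecting the circular orders. These orders determine the circular order of the endpoints of $\mathcal L$. Hence $H$ acts on $S^1$ by orientation-preserving homeomorphisms which preserve $\mathcal L$.

For a gap $v$, collapse each closed arc of $S^1$ cut off by a side of $v$. By construction, this gives a monotone map $\pi_v:S^1\to\RP$, of degree $\pm1$, which semi-conjugates the stabilizer of $v$ to $\Gamma$. It is one-to-one over $\RP\setminus\Xi$.

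\begin{lem}\label{lem:circle}
The action of $H$ on $S^1$ is minimal. If a nontrivial $g\in H$ has a fixed point, then it has exactly two, one attracting and one repelling, and the subgroup fixing both is cyclic.
\end{lem}

\begin{proof}
The stabilizer of a gap $v$ contains an element semi-conjugate under $\pi_v$ to an irrational rotation. So every orbit accumulates on the endpoints of all sides of $v$. This proves minimality.

Suppose that $g$ translates along an axis in $\mathcal T$. The leaves along this axis are nested, and shrink to a point of $S^1$ at each end. These two points are attracting and repelling, and there are no other fixed points. The subgroup fixing them acts on the axis by translations. It does so faithfully, since by malnormality no nontrivial element fixes two edges.

Otherwise $g$ preserves a gap $v$, and we regard it as an element of $\Gamma$. It is not elliptic, since it has a fixed point. If it is hyperbolic, its fixed points in $\RP$ are not in $\Xi$, and the dynamical assertion follows by applying $\pi_v$. Its fixed points in $S^1$ are in the closure of no other gap. So the subgroup fixing them preserves $v$ and centralizes $g$, and is cyclic.

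If $g$ is parabolic, it preserves a leaf $\ell$, lying between gaps $v$ and $v'$. The maps $\pi_v$ and $\pi_{v'}$ show that $g$ has no fixed point in either open arc bounded by $\ell$. Since we reversed the order at one of the two gaps, $g$ moves one arc clockwise and the other counterclockwise. Thus one endpoint of $\ell$ attracts and the other repels. The subgroup fixing both is an edge group.
\end{proof}

We use two groups $\widehat H$ of lifts of $H$ to $\RR$, each with an invariant set $B\subset Q$ of points lying over leaves of $\mathcal L$.

\smallskip
\noindent\textbf{Case I.} Take $\Gamma=\Gamma_1$. Through the maps $\pi_v$, the lift in Definition \ref{defn:admissible} gives lifts of the two vertex groups of $H$. They agree on the edge groups, because a circle homeomorphism has at most one lift with fixed points. We may lift the stable letters arbitrarily. A stable letter translates along $\mathcal T$, so it has fixed points in $S^1$, and we give one of them a lift with translation number 1. This defines a group $\widehat H\cong H$. Choose one point of $Q$ over a representative of each $H$-orbit of leaves, and let $B$ be the union of their $\widehat H$-orbits. The stabilizer of a leaf fixes the points over it, so exactly one point of $B$ lies over each leaf.

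\smallskip
\noindent\textbf{Case II.} Take $\Gamma=\Gamma_0$. Let $\widehat H$ consist of all lifts of elements of $H$, and let $B$ consist of all points of $Q$ over leaves of $\mathcal L$.

\smallskip
In both cases $B$ is closed and discrete, it meets each leaf of $Q$ at most once, and each of its points has nontrivial stabilizer.

\begin{lem}\label{lem:skew}
The action of $\widehat H$ on $Q$ satisfies (A1) and (A3).
\end{lem}

\begin{proof}
A nontrivial element which preserves a leaf of $Q$ has a fixed point in $\RR$. It is not a power of $T$. By Lemma \ref{lem:circle} it has two fixed points modulo $\ZZ$, one attracting and one repelling. This gives (A1).

In both cases $\widehat H$ contains an element $kT$, where $k$ is a lift with fixed points of a nontrivial element of $H$. Let $k^+,k^-\in S^1$ be its attracting and repelling points. Let $I\times J$ be a rectangle whose closure is a compact subset of $Q$, and put $C=[\sup J-1,\inf J]$, so that $\overline I\subset C$. By minimality there are $f_1,f_2,f_3\in\widehat H$ such that, modulo $\ZZ$,
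$$f_1(k^+)\in I,\qquad f_2(k^-)\neq k^-,\qquad f_3^{-1}(k^+)\in J .$$
Then there is an integer $n$ such that $f_1k^if_2k^{-j}f_3(C)\subset I+n$ for all large $i$ and $j$. Choose $j=i+n$. The element
$$g=f_1(kT)^if_2(kT)^{-j}f_3\in\widehat H$$
maps $C$ into $I$, so it has a fixed point in $I$. Also $g(\inf J)\in I$ and $g(\sup J)\in I+1$, so it has a fixed point in $J$. This proves (A3).
\end{proof}

\subsection{The branched cover}
Make $Q$ an orbifold with a cone point of order two at each point of $B$, and let $P$ be its universal cover. It is a bifoliated plane with a 4-prong singularity at every point over $B$. In particular, it is neither trivial nor skew. A regular leaf of $P$ projects homeomorphically to a leaf of $Q$, and a singular leaf projects as a double cover branched at one point. Let $G'$ be the group of all lifts to $P$ of elements of $\widehat H$.

\begin{prop}\label{prop:anosovlike}
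The action on $P$ of any torsion-free finite-index subgroup $G<G'$ is transitive Anosov-like and discrete, with cyclic point stabilizers. The plane $P$ has no infinite product regions.
\end{prop}

\begin{proof}
A nontrivial deck transformation which preserves a leaf is a rotation of order two about a singular point, and so does not belong to $G$. Hence a nontrivial $g\in G$ preserving a leaf $l$ has nontrivial image in $\widehat H$. By Lemma \ref{lem:skew}, this image fixes a unique point $\bar z$ in the projection of $l$. If either leaf through $\bar z$ contains a point of $B$, that point is fixed, and so equals $\bar z$. Thus $\bar z$ has a unique preimage in $l$, and (A1) lifts to $P$.

The same observation shows that point stabilizers inject into $H$, so they are cyclic by Lemma \ref{lem:circle}. An element of $\widehat H$ fixing a point of $Q$ has a lift fixing any given preimage, and a power of this lift lies in $G$. This gives (A3) and (A4). An element of $G$ close to the identity fixes two singular points lying over different leaves of $\mathcal L$, and so is trivial by Lemma \ref{lem:circle}. Thus $G$ is discrete.

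For (A2), it suffices by Baire's theorem to show that every nonempty open invariant set is dense. Let $O$ be the interior of the closure of such a set, and let $R$ be a rectangle meeting $O$. Choose $z\in R\cap O$ with nontrivial stabilizer. By (A1), both leaves through $z$ lie in $O$. If $z'\in R$ also has nontrivial stabilizer, a leaf through $z'$ meets a leaf through $z$, and (A1) gives $z'\in\overline O$. By (A3), $R\subset O$. As the nonsingular points form a connected dense set, $O=P$.

Suppose that regular leaves $l_n$ contain points $z_n$ and $z_n'$ converging to points of leaves $l$ and $l'$. The projections of the segments $[z_n,z_n']$ converge to a compact segment in a leaf of $Q$. After passing to a subsequence, the segments themselves converge to a path in a leaf of $P$, so $l=l'$. Hence (A5) holds vacuously.

Finally, on a rectangle of $P$ the projection to $Q$ is a local homeomorphism preserving both foliations. So it is a homeomorphism onto a set $(a,b)\times(a',b')$ with $b\leq a'$ and $b'\leq a+1$. The closure of this set lies in $Q$, except possibly for the corners $(b,a')$ and $(a,b')$. The inverse map extends continuously over the rest of the closure. Thus two corners and all four open sides of the rectangle lie in $P$. This excludes both totally ideal quadrilaterals and infinite product regions.
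\end{proof}

Next we determine $G'$. Write $\widehat H_v$ and $\widehat H_\ell$ for the stabilizers of a gap $v$ and a leaf $\ell$.

\begin{prop}\label{prop:splitting}
The group $G'$ is the fundamental group of a graph of groups, obtained from the splitting of $\widehat H$ given by $\mathcal T$ by inserting a vertex in the middle of each edge. The new vertex groups are as follows.
\begin{itemize}
\item In Case I they are $\ZZ\times\ZZ/2$, and both edge groups are the factor $\ZZ$.
\item In Case II they are $\ZZ\times\pi_1(\mathcal O)$, where $\mathcal O$ is an annulus with two cone points of order two. The edge groups are the two boundary subgroups of $S^1\times\mathcal O$.
\end{itemize}
\end{prop}

\begin{proof}
The geodesic flow identifies the universal cover of $T^1\HH^2$ with $Q\times\RR$. Let $p:P\times\RR\to\HH^2$ be the branched cover followed by the projection to $\HH^2$. Call a component of $p^{-1}(v)$, for a gap $v$, a \emph{chamber}, and a component of $p^{-1}(\ell)$, for a leaf $\ell$, a \emph{wall}. The walls have disjoint regular neighborhoods, and $P\times\RR$ is simply connected. So the incidence graph $\mathcal S$ of chambers and walls is a tree. The preimage of a gap in $Q\times\RR$ is simply connected and misses $B\times\RR$. Hence each chamber over $v$ maps homeomorphically onto this preimage, and is incident to exactly one wall over each side of $v$.

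The tree $\mathcal S$ can be described within $P$. Each point of $P$ determines a geodesic of $\HH^2$, and a geodesic meets a gap or a leaf in a connected set. Therefore the chambers over $v$ correspond, under projection to $P$, to the path components of the set of points whose geodesics meet $v$. The same holds for the walls over $\ell$. A chamber over $v$ and a wall over a side of $v$ are incident exactly when their projections intersect. Whether a geodesic meets $v$ or $\ell$ depends only on the circular order of endpoints. It follows that $G'$ acts on $\mathcal S$.

The deck group acts simply transitively on the chambers over $v$, and transitively on the walls over $\ell$. So $\mathcal S/G'$ is the barycentric subdivision of $\mathcal T/H$. The stabilizers of chambers and of edges map isomorphically onto the groups $\widehat H_v$ and $\widehat H_\ell$.

It remains to find the stabilizer $W$ of a wall over $\ell$. The points of $Q$ whose geodesics meet $\ell$ form a chain of open rectangles, joined at corners lying over $\ell$. The projection of the wall to $P$ is a connected union of lifts of these rectangles and corners. We have
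$$\widehat H_\ell=\langle h\rangle\times(\widehat H\cap\langle T\rangle),$$
where $h$ preserves each rectangle of the chain, and each quadrant at each corner. If a lift $h'$ of $h$ preserves one lifted rectangle of the wall, it preserves the adjacent ones, and hence all of them. So $h'$ fixes every edge of $\mathcal S$ at the wall. Its commutator with any element of $W$ is a deck transformation preserving a rectangle, and is therefore trivial. Thus $W=\langle h'\rangle\times W'$, where $W'$ consists of the lifts of elements of $\widehat H\cap\langle T\rangle$ which preserve the wall.

In Case I the chain contains a single point of $B$, so $W'=\ZZ/2$. In Case II, $W'$ acts on $P\times\RR$ by deck transformations over $T^1\HH^2$. The quotient of a regular neighborhood of the wall is the unit tangent bundle of a collar of $\ell$, with the two lines of vectors tangent to $\ell$ as cone locus. This is $\RR\times\mathcal O$, and its two boundary components correspond to the two orbits of incident chambers.
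\end{proof}

Define a homomorphism $G'\to\ZZ/2$ which sends each rotation about a singular point to $1$, and kills the old vertex groups and the stable letters. In Case II this is consistent because $\mathcal O$ has an even number of cone points. Let $G$ be the kernel. A torsion element of $G'$ is conjugate into a vertex group, and so is one of these rotations. Hence $G$ is torsion-free, and Proposition \ref{prop:anosovlike} applies to it.

\subsection{Proof of Theorem \ref{thm:hyperbolic}}
We use Case I. By Proposition \ref{prop:splitting}, $G'$ is obtained from $H$ by amalgamating with $\langle h_i\rangle\times\ZZ/2$ along each of the eight edge groups $\langle h_i\rangle$. Both $H$ and $G'$ are word-hyperbolic by \cite{BF}, since the $\langle h_i\rangle$ form a malnormal family in $\Gamma_1$.

Recall that $\Gamma_1$ is the fundamental group of two copies of $\Sigma_0$ joined by an annulus attached along $w$. Doubling, we see that $H$ is the fundamental group of two closed surfaces of genus three, joined by two annuli attached along $w$ and its mirror image. In particular $H$ is one-ended. In any action of $G'$ on a tree with finite edge stabilizers, $H$ fixes a vertex. This is the only vertex fixed by $h_i$, so the centralizer of $h_i$ fixes it too. Hence $G'$ is one-ended, and so is $G$.

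Consider the splitting of $H$ along the two annuli. Let $\Pi$ be one of its closed surface vertex groups. Its boundary is a circle in $\partial H$. By the choice of $w$, there are three edge groups in $\Pi$ whose pairs of endpoints are pairwise linked. The boundary of the vertex group at the other end of each of these edges is a circle, which meets $\partial\Pi$ exactly in that pair. These three circles are disjoint, because the three vertex groups are quasiconvex and intersect pairwise trivially. Taking an arc from each, we find a copy of $K_{3,3}$ in $\partial H$.

By the compact core theorem and geometrization, a one-ended, torsion-free, word-hyperbolic 3-manifold group acts convex cocompactly on $\HH^3$, so its boundary embeds in $S^2$. Hence no finite-index subgroup of $H$ is a 3-manifold group. Since $H<G$, and subgroups of 3-manifold groups are 3-manifold groups, the same is true of $G$. \qed

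\subsection{Proof of Theorem \ref{thm:manifold}}
We use Case II. Here $\widehat H_v\cong\pi_1(\Sigma_0\times S^1)$, and its edge groups are the boundary subgroups. By Proposition \ref{prop:splitting}, $G'$ is the fundamental group of a closed 3-orbifold, obtained by gluing two copies of $\Sigma_0\times S^1$ and four copies of $S^1\times\mathcal O$ along tori. The double cover corresponding to $G$ is a closed graph manifold $M$.

Let $\rho\in\widehat H_v$ be a lift of an elliptic element of $\Gamma_0$. Its translation number is irrational. So there are elements $f_n\in\langle\rho,T\rangle$ whose translation numbers are nonzero and tend to zero. They have no fixed points in $Q$. The map $\pi_v$ semi-conjugates them to rotations, so $f_n(x)\to x$ for every $x\in\RR$ lying over $\pi_v^{-1}(\RP\setminus\Xi)$.

Choose $\bar z\in Q$ with both coordinates of this kind. It belongs to the open set $Q_v$ of points whose geodesics meet $v$. The projection to $P$ of a chamber over $v$ maps homeomorphically onto $Q_v$. The stabilizer of this chamber lies in $G$, and maps isomorphically onto $\widehat H_v$. Lifting $\bar z$ and the $f_n$, we obtain a nonsingular point $z\in P$ and elements $\tilde f_n\in G$, without fixed points, such that $\tilde f_n(z)\to z$. By Theorem \ref{thm:closing}, this cannot happen in the orbit space of a pseudo-Anosov flow on a closed 3-manifold. \qed

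\subsection{Remarks on the proofs}
Theorems \ref{thm:hyperbolic} and \ref{thm:manifold} show that the additional hypotheses in the reconstruction theorems of \cite{BWZ,BFM25} do not follow from the Anosov-like axioms, even for finitely presented groups with cyclic point stabilizers. The chambers play the role of the free Seifert pieces of Barbot and Fenley \cite{BarbotFenley}. The axioms allow the Fuchsian group of such a piece to be replaced by an indiscrete one.

The constructions leave the following cases untouched.

\begin{ques}
Is every finitely generated convergence group on $S^2$ covered by a Kleinian group? In particular, is this so for geometrically infinite convergence actions of closed surface groups?
\end{ques}

\begin{ques}
Does Conjecture \ref{conj:AL} hold for fundamental groups of closed hyperbolic 3-manifolds? Does it hold for planes without singularities?
\end{ques}

\end{document}
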